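\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{deff}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hh}{\mathbb{H}}
\newcommand{\St}{\mathbb{S}}
\newcommand{\oh}{\mathcal{O}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\SL}{\mathrm{SL}}
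\newcommand{\ddb}{\partial_z\partial_{\bar z}}

\begin{document}

\title[Maximal degenerations with everywhere good reduction]{Maximal degenerations with everywhere good reduction and bounds for the conformal radius}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\to Y$ be a smooth projective family over a hyperbolic curve over $\Q$, and let $t$ be a formal parameter at a rational cusp. Suppose that the family has good reduction over $\Z((t))$ and that the monodromy at the cusp is maximally unipotent on $\mathrm{H}^w$ for some $w\geq 1$. We prove that the conformal radius of the cusp, measured in $t$, is at most $1$. Equality forces $Y$ to be a modular curve, and the maximally degenerate part of $\mathrm{H}^w$ to be the $w$-th symmetric power of the universal elliptic curve up to a twist with finite monodromy. Neither $w$ nor the Betti numbers are restricted. In particular, $\mathbb{P}^1_{\Z}\setminus\{0,1,\infty\}$ carries no maximally degenerate family, and over the moduli stack of elliptic curves over $\Z$ all maximal degeneration comes from the universal curve. The proof combines the theorem of Fontaine and Abrashkin with a sharp Schwarz lemma for variations of Hodge structure.
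\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a number field, $Y$ a smooth geometrically connected hyperbolic curve over $K$, and $y_0$ a $K$-rational cusp of $Y$. Fix a formal parameter $t$ at $y_0$, so that the completed local ring of the compactification at $y_0$ is $K[[t]]$. We say that a smooth projective morphism $f:X\to Y$ has \emph{good reduction over $\oh_K((t))=\oh_K[[t]][1/t]$} if $X\times_Y\Spec K((t))$ is the base change of a smooth proper $\oh_K((t))$-scheme. No prime is inverted in this condition. Restrictions on objects with no bad primes are usually derived from ramification bounds, and they concern cohomology of small degree. This paper proves a restriction that holds in every degree and is sharp.

Two invariants enter the statement. The first is the logarithm $N$ of the monodromy around $y_0$ on $\mathrm{H}^w$ of the fibres. This monodromy is unipotent when $f$ has good reduction (Corollary~\ref{cor:unipotent}), and $N^{w+1}=0$. The family is \emph{maximally degenerate in degree $w$} if $N^w\neq0$. We also consider the condition
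\begin{equation}\tag{$*$}\label{star}
N\text{ has no Jordan block of size exactly }w.
\end{equation}
For the second invariant, let $\sigma:K\to\C$ be an embedding. Write $Y_\sigma(\C)=\Gamma_\sigma\backslash\Hh$ in such a way that $y_0$ corresponds to $\infty$ and has stabilizer generated by $z\mapsto z+1$. Then $\zeta=e^{2\pi iz}$ is a local coordinate at $y_0$, and the \emph{conformal radius} of the cusp is
$$R_\sigma=\left|\frac{dt}{d\zeta}(y_0)\right|.$$
Let $\St$ denote the standard variation of Hodge structure on $\Hh$, with fibres $\mathrm{H}^1(\C/(\Z+\Z z),\R)$.

\begin{thm}[Proposition~\ref{prop:star}, Theorem~\ref{thm:main}]\label{thm:intro}
Suppose that $f$ has good reduction over $\oh_K((t))$ and is maximally degenerate in some degree $w\geq1$. If $K\neq\Q$, assume \eqref{star}; for $K=\Q$ it holds automatically. Then:
\begin{enumerate}
\item $\prod_\sigma R_\sigma\leq1$.
\item If $\prod_\sigma R_\sigma=1$, then each $\Gamma_\sigma$ is conjugate to a group commensurable with $\mathrm{PSL}_2(\Z)$. Moreover $\mathrm{R}^wf_{\sigma*}\Q=V_1\oplus V_2$, where $N^w=0$ on $V_2$, and $V_1\otimes\R\simeq\Sym^w\St\otimes U$ with $U$ of finite monodromy.
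\end{enumerate}
\end{thm}

\begin{rem}\label{rem:intro}
Here are three concrete consequences, proved in \S\ref{subsec:consequences}.
\begin{enumerate}
\item If $0<|n|<16$, no smooth projective family over $\Z[t,1/t(1-nt)]$ is maximally degenerate at $t=0$ in any degree. For $|n|=16$ such families exist in all degrees. In particular, no family of Calabi--Yau varieties over $\mathbb{P}^1_\Z\setminus\{0,1,\infty\}$, of any positive dimension, has a large complex structure limit.
\item Let $\M_{1,1}$ be the moduli stack of elliptic curves over $\Z$, with universal curve $\mathcal{E}$. For every smooth projective family over $\M_{1,1}$ and every $w\geq1$,
$$\mathrm{R}^wf_*\Q\simeq\big(\Sym^w\mathrm{H}^1(\mathcal{E})\big)^{\oplus r}\oplus V_2,$$
where all Jordan blocks of $N$ on $V_2$ have size at most $w-1$.
\item Every polarized abelian scheme over $\M_{1,1}$ is isomorphic, as an abelian scheme, to a power of $\mathcal{E}$.
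\end{enumerate}
\end{rem}

We recall where these questions come from. Fontaine \cite{Fon85} and Abrashkin \cite{Abr87} proved that there is no non-zero abelian scheme over $\Z$. They later showed that a smooth proper $\Z$-scheme has $h^{p,q}=0$ for $p\neq q$ and $p+q\leq3$ \cite{Fon93,Abr90}. The method is to bound the ramification of torsion \'etale cohomology and to compare the result with lower bounds for discriminants. The local input has since been extended by Hattori \cite{Hat09}, by Caruso and Liu \cite{CL11}, and by \v{C}oupek \cite{Cou21,Cou24}, who bounds the ramification of mod $p$ cohomology in every degree. These bounds grow with the degree. The lower bounds for root discriminants, on the other hand, stay below an absolute constant. The global argument can therefore reach only finitely many degrees.

A second group of results concerns finite covers of arithmetic surfaces, that is, the case $w=0$. There the role of the discriminant bound is played by an archimedean capacity, of which $R_\sigma$ is an instance. Ihara \cite{Iha94} and Bost \cite{Bos99} proved in this way that certain arithmetic surfaces, among them $\mathbb{P}^1_\Z\setminus\{0,1,\infty\}$, are simply connected. Bost and Charles \cite{BC22} proved finiteness of the fundamental group under a general positivity hypothesis. Modular curves with the parameter $q$ have radius exactly $1$, and this borderline case is the setting of the unbounded denominators theorem of Calegari, Dimitrov and Tang \cite{CDT25}. Without positivity the fundamental group can be infinite, as shown by Chenal \cite{Che26} and by Keller and Pagano \cite{KP26}. Theorem~\ref{thm:intro} is a capacity bound for local systems with infinite monodromy, together with a description of the borderline case.

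The starting point of the proof is that, whatever $w$ is, a maximal degeneration has an invariant that lives in weights $\leq2$ of the limit mixed Hodge structure. It is the leading coefficient $c$ of the canonical coordinate $q=ct+\cdots$ of mirror symmetry \cite{Mor93,Del97}. This part of the limit is governed by a $1$-motive, and the theorem of Fontaine and Abrashkin applies to its abelian part. We show that $c$ is a unit, and then play the product formula against an archimedean inequality.

\begin{thm}[Propositions~\ref{prop:ahlfors} and \ref{prop:unit}, Theorem~\ref{thm:schwarz}]\label{thm:intro2}\
\begin{enumerate}
\item Let $\bigoplus_{p=0}^wE^p$ be a polarized variation of Hodge structure of weight $w$ on $\Hh$, and let $\theta$ be its Higgs field evaluated on $\partial_z$. Then the operator norm of $\theta:E^p\to E^{p-1}$ is at most $\sqrt{p(w+1-p)}/(2\im z)$.
\item A maximally degenerate variation on the punctured unit disc that satisfies \eqref{star} has $|c|\leq1$. The inequality is strict unless its pull-back to $\Hh$ contains $\Sym^w\St$.
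\item In the situation of Theorem~\ref{thm:intro}, the constant $c$ taken with respect to $t$ is an algebraic unit. Up to roots of unity, its conjugates are canonical constants of the conjugate families.
\end{enumerate}
\end{thm}

For $w=1$, part (2) is the classical Schwarz lemma, because $q$ maps the disc to itself. In higher weight $q$ is a priori defined only near the origin, so that argument is not available. Part (1) takes its place. Its proof uses the method of Ahlfors \cite{Ahl38} and the curvature formula of Griffiths \cite{Gri70}. When all $E^p$ have rank one, the relevant equations form a Toda system, and comparison results of this kind were obtained by Dai and Li \cite{DL20}; see also \cite{Li22}. Working with operator norms removes all dependence on the ranks. The form of the extremal variations is familiar from the Arakelov equality of Viehweg and Zuo \cite{VZ04}. The idea of proving that $c$ is algebraic by means of a limit $1$-motive is due to Vologodsky \cite{Vol07}.

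The scope of the result should be stated plainly. It does not improve the local ramification bounds, and it does not extend the range $p+q\leq3$ for a single smooth proper $\Z$-scheme. It concerns families, and it gives no bound on $R_\sigma$ when $N^w=0$; see Remark~\ref{rem:limits}.

The paper is organized as follows. In \S\ref{sec:prep} we collect facts on variations of Hodge structure and on lisse sheaves over $\oh_K((t))$. In \S\ref{sec:constant} we define the canonical constant and prove the two Schwarz lemmas. In \S\ref{sec:cohomology} we show that canonical constants of families with good reduction are units. In \S\ref{sec:bounds} we deduce Theorem~\ref{thm:intro} and its consequences, and compare them with earlier results.

We use the following notation. We write $z=x+iy\in\Hh$ and $\lambda=1/(4y^2)$, so that $\ddb\log\lambda=2\lambda$. The weight $w\geq1$ is fixed, and we set
$$\kappa_p=p(w+1-p)\qquad(0\leq p\leq w+1).$$
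Thus $\kappa_0=\kappa_{w+1}=0$, $\;2\kappa_p-\kappa_{p-1}-\kappa_{p+1}=2$, and $\kappa_1\cdots\kappa_w=(w!)^2$. The absolute Galois group of a field $F$ is denoted by $G_F$. All $1$-motives are taken up to isogeny.

\section{Preparations}\label{sec:prep}

\subsection{Variations of Hodge structure}\label{subsec:vhs}

By a \emph{variation} we mean a polarized real variation of Hodge structure of weight $w$ on $\Hh$ whose Hodge types $(p,w-p)$ satisfy $0\leq p\leq w$. It consists of a real vector space $V$, a $(-1)^w$-symmetric form $Q$, and decompositions $V_\C=\bigoplus_{p=0}^wE^p_z$ that depend real analytically on $z$. Norms and adjoints refer to the Hodge metric. We have $|Q(a,b)|\leq\|a\|\|b\|$ for all $a,b$, and $\|a\|^2=|Q(a,\bar a)|$ for $a\in E^p$.

The flat connection decomposes as
$$\partial_z=D+\theta,\qquad\partial_{\bar z}=\bar D+\theta^*.$$
Here $(D,\bar D)$ is a metric connection preserving each $E^p$, and $\theta E^p\subseteq E^{p-1}$. The operator $\theta^*$ is both the adjoint and the complex conjugate of $\theta$. Flatness gives
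$$[\bar D,\theta]=0,\qquad[D,\theta^*]=0,\qquad[\bar D,D]=[\theta,\theta^*].$$
It follows that a nowhere vanishing local section $e$ of $E^p$ with $\bar De=0$ satisfies
\begin{equation}\label{eq:curvature}
\ddb\log\|e\|^2=\frac{\|\theta^*e\|^2-\|\theta e\|^2+\|(De)^\perp\|^2}{\|e\|^2},
\end{equation}
where $\perp$ denotes the component orthogonal to $e$. This is Griffiths' curvature formula \cite{Gri70}.

The standard variation $\St$ has a basis $e_1,e_0$ with $E^1_z=\C(e_1+ze_0)$, and it is $\SL_2(\R)$-equivariant. On $E^1$ one has $\theta^*\theta=\lambda$. By the representation theory of $\mathfrak{sl}_2$,
\begin{equation}\label{eq:model}
\theta^*\theta=\kappa_p\lambda\quad\text{on the line }E^p\text{ of }\Sym^w\St.
\end{equation}
In particular $\Sym^w\St$ is a simple variation, and its endomorphisms are the real scalars.

We call a variation \emph{periodic} if it is given together with a unipotent $T=e^N\in\mathrm{Aut}(V,Q)$ such that $E^p_{z+1}=TE^p_z$. This is the same as a variation on the punctured disc $0<|\zeta|<1$ with unipotent monodromy. We use the following results of Schmid \cite[Theorems 4.9 and 6.16]{Sch73}. If $F_z$ is the Hodge filtration, then $e^{-zN}F_z$ is a holomorphic function of $\zeta$ that extends to $\zeta=0$. Its value $F$ there, together with the weight filtration $W$ of $N$ centred at $w$, is a mixed Hodge structure. It is polarized by $Q$ and $N$, and $N$ has type $(-1,-1)$.

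Since $F^0=V_\C$ and $F^{w+1}=0$, this has the following consequences.
\begin{itemize}
\item $W_{-1}=0$ and $W_{2w}=V$. The space $W_0=N^wV$ has type $(0,0)$, and $\Gr^W_{2w}$ has type $(w,w)$.
\item $Q(W_a,W_b)=0$ for $a+b<2w$, and $Q$ pairs $W_0$ and $\Gr^W_{2w}$ perfectly.
\item The symmetric form $S(a,b)=Q(N^wa,b)$ factors through $\Gr^W_{2w}$ and is definite there.
\item The number of Jordan blocks of size $w$ is $\dim\Gr^W_1=\dim\Gr^W_{2w-1}$.
\end{itemize}

Let $t$ be another local coordinate, with $dt/d\zeta=\rho$ at the origin. The limit filtration with respect to $t$ is
\begin{equation}\label{eq:rescale}
F_t=\exp\Big(-\frac{\log\rho}{2\pi i}N\Big)F.
\end{equation}
We use this formula to define $F_t$ also when $t$ is only a formal parameter. The mixed Hodge structure on $\ker N$ does not depend on the coordinate.

\subsection{Lisse sheaves over $\oh_K((t))$}

Let $I\simeq\widehat{\Z}(1)$ be the kernel of $G_{K((t))}\to G_K$. Call a $\Q_\ell$-representation of $G_{K((t))}$ \emph{good} if it comes from a lisse sheaf on $\Spec\oh_K((t))[1/\ell]$. Direct sums, tensor products and duals of good representations are good. If $f$ has good reduction over $\oh_K((t))$, its $\ell$-adic cohomology is good for every $\ell$, by smooth and proper base change.

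\begin{lem}\label{lem:abhyankar}
Let $V_\ell$ be a good representation. Then $I$ acts on $V_\ell$ through a pro-$\ell$ group, and the action of $G_K$ on $V_\ell^I$ is unramified at all finite places not above $\ell$.
\end{lem}

\begin{proof}
Let $\mathfrak{p}$ be a place of $K$ above $p\neq\ell$, and let $L$ be the completion of the maximal unramified extension of $K_{\mathfrak p}$. The ring $A=\oh_L[[t]]$ is regular and strictly henselian. Every finite \'etale cover of $A[1/t]$ is tame along $t=0$, because the generic point of this divisor has characteristic $0$. By Abhyankar's lemma \cite[XIII, 5.3]{SGA1}, every connected such cover is obtained by adjoining $t^{1/n}$ with $p\nmid n$.

Hence $G_{L((t))}$ acts on $V_\ell$ through $\prod_{p'\neq p}\Z_{p'}(1)$, and $I$ surjects onto this group. So the image of $I$ has order prime to $p$. Also every vector fixed by $I$ is fixed by $G_{L((t))}$, which surjects onto an inertia group of $G_K$ at $\mathfrak p$.
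\end{proof}

\begin{cor}\label{cor:unipotent}
If $f$ has good reduction over $\oh_K((t))$, the monodromy around $y_0$ is unipotent in every degree.
\end{cor}

\begin{proof}
The eigenvalues are roots of unity by the monodromy theorem. By Lemma~\ref{lem:abhyankar}, their orders are powers of $\ell$ for every prime $\ell$.
\end{proof}

\section{The canonical constant}\label{sec:constant}

\subsection{Definition and basic properties}

Let $V$ be a periodic variation satisfying \eqref{star}, so that $W_1=W_0$ and $W_{2w-1}=W_{2w-2}$. Put $B(a,b)=Q(N^{w-1}a,b)$. This form is alternating.

\begin{deff}\label{def:c}
Let $v\in V$ be a real vector with $N^wv\neq0$. Choose $\omega\in F^w$ such that $\eta=\omega-v$ lies in $W_{2w-2}\otimes\C$, and set
$$\tau(v)=\frac{B(\omega,v)}{S(v,v)}=\frac{B(\eta,v)}{S(v,v)},\qquad c(v)=e^{2\pi i\tau(v)}.$$
We call $c(v)$ a \emph{canonical constant} of $V$. The same formulas with $F_t$ in place of $F$ define $\tau_t(v)$ and $c_t(v)$.
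\end{deff}

Such an $\omega$ exists because $\Gr^W_{2w}$ has type $(w,w)$. Its choice does not matter, since $N^{w-1}$ maps $F^w\cap W_{2w-2}$ into $F^1\cap W_0=0$. We may choose $\omega$ linearly in $v$. Therefore
\begin{equation}\label{eq:quadratic}
v\longmapsto S(v,v)\im\tau(v)\ \text{ extends to a real quadratic form on }V.
\end{equation}
We have $B(e^{\alpha N}\omega,v)=B(\omega,v)+\alpha S(v,v)$ for $\alpha\in\C$. So \eqref{eq:rescale} gives
\begin{equation}\label{eq:crescale}
c(v)=\rho\,c_t(v).
\end{equation}

The imaginary part of $\tau(v)$ is the second coefficient in the expansion of a Hodge norm.

\begin{lem}\label{lem:asymptotics}
There is a section $s$ of $E^w$, defined for large $y$, such that as $y\to\infty$
\begin{align*}
Q(\theta^ws,s)&=S(v,v)+O(e^{-2\pi y}),\\
\|s\|^2&=\frac{(2y)^w}{w!}\,|S(v,v)|\Big(1+\frac{w\im\tau(v)}{y}+O(y^{-2})\Big).
\end{align*}
\end{lem}

\begin{proof}
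Extend $\omega$ to a holomorphic section $\omega(\zeta)$ of $e^{-zN}F^w_z$ near $\zeta=0$, and put $s=e^{zN}\omega(\zeta)$. Then $\partial_z^ws=e^{zN}(N^w\omega+O(\zeta))$. The component of $\partial_z^ws$ in $E^0$ is $\theta^ws$, and the other components pair to zero with $s$. Since $e^{zN}$ preserves $Q$ and $S(\omega,\omega)=S(v,v)$, the first formula follows.

For the second, note that $Q(s,\bar s)=Q(e^{2iyN}\omega,\bar\omega)+O(y^we^{-2\pi y})$, and
$$Q(e^{2iyN}\omega,\bar\omega)=\frac{(2iy)^w}{w!}S(v,v)+\frac{(2iy)^{w-1}}{(w-1)!}B(\omega,\bar\omega)+O(y^{w-2}).$$
We have $B(\eta,\bar\eta)=0$ because $N^{w-1}\eta\in W_0\otimes\C$. Hence
$$B(\omega,\bar\omega)=B(\eta,v)+B(v,\bar\eta)=2i\,S(v,v)\im\tau(v),$$
which gives the claim.
\end{proof}

\subsection{A Schwarz lemma for the Higgs field}

Let $V$ be any variation. Using operator norms, define a continuous function on $\Hh$ by
$$m=\max_{1\leq p\leq w}\ \frac{\|\theta:E^p\to E^{p-1}\|^2}{\kappa_p}.$$
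For $1\leq p\leq w$, call a non-zero vector $e\in E^p_z$ \emph{extremal} if $\|\theta e\|^2=\kappa_pm(z)\|e\|^2$. Such a vector realizes the operator norm, so $\theta^*\theta e=\kappa_pm(z)e$.

\begin{lem}\label{lem:touch}
Let $\mu$ be a smooth positive function near $z_0$ such that $m\leq\mu$ and $m(z_0)=\mu(z_0)$.
\begin{enumerate}
\item At $z_0$ we have $\ddb\log\mu\geq2\mu$.
\item Suppose that $\mu=\lambda$, and let $e\in E^p_{z_0}$ be extremal. Then $\theta e$ is extremal if $p>1$, and $\theta^*e$ is extremal if $p<w$. Moreover $[D,y^2\theta]\,e=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Take an extremal unit vector $e\in E^p_{z_0}$. Extend it to a local section of $E^p$ with $\bar De=0$ and $(De)(z_0)=0$. The function
$$\phi=\log\|\theta e\|^2-\log\|e\|^2$$
is smooth near $z_0$. It satisfies $\phi-\log\mu\leq\log\kappa_p$, with equality at $z_0$. Apply \eqref{eq:curvature} to $e$ and to $\theta e$. At $z_0$ we obtain
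\begin{align*}
\ddb\log\mu\ \geq\ \ddb\phi
&=2\kappa_p\mu-\frac{\|\theta^2e\|^2}{\|\theta e\|^2}-\|\theta^*e\|^2+\frac{\|(D\theta e)^\perp\|^2}{\|\theta e\|^2}\\
&\geq(2\kappa_p-\kappa_{p-1}-\kappa_{p+1})\mu=2\mu.
\end{align*}
Here we used that $\theta^*|_{E^p}$ and $\theta|_{E^{p+1}}$ have the same norm. This proves (1).

If $\mu=\lambda$, all these inequalities are equalities. Thus at $z_0$
$$\|\theta^2e\|^2=\kappa_{p-1}\lambda\|\theta e\|^2,\qquad\|\theta^*e\|^2=\kappa_{p+1}\lambda,\qquad(D\theta e)^\perp=0.$$
The first equality says that $\theta e$ is extremal when $p>1$. The second shows that $e$ realizes the norm of $\theta^*|_{E^p}$. So $\theta\theta^*e=\kappa_{p+1}\lambda e$, and $\theta^*e$ is extremal when $p<w$.

The third equality gives $D\theta e=\alpha\theta e$ at $z_0$, where $\alpha=\partial_z\log\|\theta e\|^2=\partial_z\phi$. Since $\phi-\log\lambda$ has a maximum at $z_0$, we get $\alpha=-\partial_z\log y^2$. Hence $D(y^2\theta e)=0$ at $z_0$. As $De$ also vanishes there, $[D,y^2\theta]e=0$.
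\end{proof}

\begin{prop}\label{prop:ahlfors}
Every variation satisfies $m\leq\lambda$.
\end{prop}

\begin{proof}
Let $\{|z-a|<r\}$ be a disc with closure in $\Hh$, and put $\lambda'=r^2/(r^2-|z-a|^2)^2$. Then $\ddb\log\lambda'=2\lambda'$, and $m/\lambda'$ tends to $0$ at the boundary of the disc. If $m$ is not identically zero on the disc, then $m/\lambda'$ attains a maximum $C>0$. Lemma~\ref{lem:touch}(1) for $\mu=C\lambda'$ gives $C\leq1$. So $m\leq\lambda'$. Now take $a=i\sqrt{r^2+1}$ and let $r\to\infty$. These discs exhaust $\Hh$, and $\lambda'\to\lambda$ pointwise.
\end{proof}

We need to understand both the case of equality and the size of the defect near the cusp.

\begin{prop}\label{prop:equality}
If $m=\lambda$ everywhere, there is a non-zero morphism of variations $\Sym^w\St\to V$.
\end{prop}

\begin{proof}
Let $\mathcal{L}_z$ be the space of complex linear maps $\Sym^w\St_\C\to V_\C$ that preserve the Hodge decompositions at $z$ and commute with $\theta$ and $\theta^*$ at $z$.

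First we show that $\mathcal{L}_z\neq0$ for every $z$. By Lemma~\ref{lem:touch}(2), there is an extremal $e\in E^w_z$, and the vectors $e,\theta e,\dots,\theta^{w-1}e$ are all extremal. So $\theta$ and $\theta^*$ act on the span of $e,\dots,\theta^we$ by the same formulas as in \eqref{eq:model}. This gives a non-zero element of $\mathcal{L}_z$.

Next, let $\psi\in\mathcal{L}_z$. By \eqref{eq:model}, $\psi$ sends each vector of $E^p$ with $p\geq1$ to an extremal vector or to zero. The operator $[D,y^2\theta]$ kills extremal vectors by Lemma~\ref{lem:touch}(2), and it kills $E^0$ for degree reasons. Hence $[D,y^2\theta]\circ\psi=0$. The same reasoning shows that $[D,y^2\theta]=0$ on $\Sym^w\St$.

On the non-empty open set where $\dim\mathcal{L}_z$ is minimal, the spaces $\mathcal{L}_z$ form a smooth subbundle $\mathcal{L}$ of the trivial bundle $\Hom(\Sym^w\St,V)_\C$. Let $\psi$ be a smooth section of $\mathcal L$. Apply $D$ to the relations $[y^2\theta,\psi]=0$ and $[\theta^*,\psi]=0$. By the previous paragraph and the identity $[D,\theta^*]=0$, we find that $D\psi$ is again a section of $\mathcal{L}$. Therefore so is $\partial_z\psi=D\psi+[\theta,\psi]=D\psi$. Complex conjugation exchanges $\theta$ and $\theta^*$, so it preserves $\mathcal{L}$. Hence $\mathcal{L}$ is also stable under $\partial_{\bar z}$.

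Thus $\mathcal{L}$ is flat. So some non-zero constant map preserves the Hodge decompositions on an open set. By real analyticity it does so on all of $\Hh$. Its real or its imaginary part is the required morphism.
\end{proof}

\begin{prop}\label{prop:defect}
Let $V$ be periodic, and suppose that $m<\lambda$ at some point. Then there is $\varepsilon>0$ such that $m\leq\lambda e^{-\varepsilon/y}$ for all $y\geq1$.
\end{prop}

\begin{proof}
Put $g=\log(m/\lambda)$. By Proposition~\ref{prop:ahlfors}, this is a continuous function with values in $[-\infty,0]$. Write $\Delta=4\ddb$.

We claim that if $h$ is smooth, then $g+h$ has no positive local maximum at a point where $y^2\Delta h\geq2h$. Indeed, let $C>0$ be such a maximum. Then $\mu=\lambda e^{C-h}$ satisfies the hypothesis of Lemma~\ref{lem:touch} at that point. But there
$$\ddb\log\mu=2\lambda-\lambda y^2\Delta h\leq2\lambda(1-h)\leq2\lambda e^{-h}<2\mu,$$
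which contradicts the lemma.

We apply the claim twice. Choose $z_1$ with $g(z_1)<0$, and let $r$ be the hyperbolic cosine of the hyperbolic distance to $z_1$. There are $\delta>0$ and $r_0>1$ such that $g\leq-\delta$ for $r\leq r_0$. For $h=\delta r^{-A}$ we have
$$y^2\Delta h=(r^2-1)\frac{d^2h}{dr^2}+2r\frac{dh}{dr}=\big(A(A+1)(1-r^{-2})-2A\big)h.$$
If $A$ is large, this is at least $2h$ for $r\geq r_0$. Now $g+h\leq0$ for $r\leq r_0$, and $g+h\leq h\to0$ as $r\to\infty$. If $g+h$ were positive somewhere, it would attain a positive maximum in the region $r>r_0$, against the claim. So $g\leq-h<0$ everywhere.

Since $g$ is invariant under $z\mapsto z+1$, there is $\varepsilon>0$ with $g\leq-\varepsilon$ on the line $y=1$. Take $h=\varepsilon/y$, for which $y^2\Delta h=2h$. The function $g+h$ is periodic, it is $\leq0$ for $y=1$, and it is at most $h$, which tends to $0$ as $y\to\infty$. By the claim, $g+h\leq0$ for $y\geq1$.
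\end{proof}

\subsection{A Schwarz lemma for the canonical constant}

The defect in Proposition~\ref{prop:defect} has order $1/y$. This is exactly the order of the term that carries $\tau(v)$ in Lemma~\ref{lem:asymptotics}.

\begin{thm}\label{thm:schwarz}
Let $V$ be a periodic variation satisfying \eqref{star}, and let $v\in V$ with $N^wv\neq0$. Then $|c(v)|\leq1$. If there is no non-zero morphism of variations $\Sym^w\St\to V$ on $\Hh$, then $|c(v)|<1$.
\end{thm}

\begin{proof}
We have $m\leq\lambda e^{-\varepsilon/y}$ for $y\geq1$, with $\varepsilon=0$ in general by Proposition~\ref{prop:ahlfors}. Under the additional hypothesis we may take $\varepsilon>0$, by Propositions~\ref{prop:equality} and \ref{prop:defect}. For the section $s$ of Lemma~\ref{lem:asymptotics},
$$|Q(\theta^ws,s)|\leq(\kappa_1\cdots\kappa_w\,m^w)^{1/2}\,\|s\|^2\leq\frac{w!}{(2y)^w}\,e^{-w\varepsilon/(2y)}\,\|s\|^2.$$
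Insert the two expansions of that lemma and divide by $|S(v,v)|$. This gives
$$1\leq1+\frac{w}{y}\Big(\im\tau(v)-\frac{\varepsilon}{2}\Big)+O(y^{-2}).$$
Hence $\im\tau(v)\geq\varepsilon/2$, that is, $|c(v)|\leq e^{-\pi\varepsilon}$.
\end{proof}

\section{Canonical constants for cohomology}\label{sec:cohomology}

We return to the curve $Y$, the cusp $y_0$ and the parameter $t$. From now on $\sigma$ denotes an embedding $\overline{K}\to\C$.

Given a smooth projective family over a non-empty open subset of $Y$ and a degree $n$, let $V_\sigma$ be the rational limit cohomology at $y_0$ of its base change along $\sigma$. Let $V_\ell$ be the $\ell$-adic cohomology of its geometric fibre over $K((t))$. There are comparison isomorphisms $V_\sigma\otimes\Q_\ell\simeq V_\ell$ \cite[XIV]{SGA7}. They are compatible with cup products, Chern classes and specialization maps. They carry the action of the local fundamental group $\Z(1)$ to the action of $I=\widehat\Z(1)$. In particular, the Jordan type of $N$ does not depend on $\sigma$.

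\subsection{The limit $1$-motive}

Let $H$ be a graded-polarizable rational mixed Hodge structure whose types $(p,q)$ satisfy $p,q\geq0$. Let $H_{(1)}\subseteq W_2H$ be the preimage of the space of rational $(1,1)$-classes in $\Gr^W_2H$. This is the largest substructure whose types satisfy $p,q\leq1$. By \cite[10.1.3]{Del74}, the Hodge realization $T_\Q$ is an equivalence from $1$-motives over $\C$ to structures of the form $H_{(1)}(1)$. We use Deligne's conjecture on $1$-motives \cite[10.4.1]{Del74}, which is known in the following form.

\begin{thm}[\cite{BRS03}, \cite{Ram04}]\label{thm:deligne}
Let $Z$ be a reduced projective $K$-scheme, and let $n\geq0$. There are a $1$-motive $M$ over $K$ and $G_K$-equivariant injections $V_\ell M\to\mathrm{H}^n(Z_{\overline K},\Q_\ell(1))$ with the following property. For every $\sigma$, they are induced, through the comparison isomorphisms, by an isomorphism of mixed Hodge structures $T_\Q(M_\sigma)\simeq\mathrm{H}^n(Z_\sigma,\Q)_{(1)}(1)$.
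\end{thm}

A subobject of a $1$-motive is determined by a subspace of its lattice and a semi-abelian subvariety. So every subobject of $M_\sigma$ is defined over $\overline K$, and it is determined by its $\ell$-adic realization.

\begin{lem}\label{lem:limitmotive}
Consider a smooth projective family over a non-empty open subset of $Y$, with unipotent monodromy at $y_0$ in degree $n$. There are a $1$-motive $M$ over $K$ and $G_K$-equivariant injections $V_\ell M\to V_\ell^I(1)$ which, for every $\sigma$, are induced by an isomorphism
$$T_\Q(M_\sigma)\simeq(\ker N|_{V_\sigma})_{(1)}(1).$$
\end{lem}

\begin{proof}
By resolution of singularities, the family extends across $y_0$ to a projective morphism whose total space is smooth over $K$. Let $Z$ be its reduced fibre at $y_0$. The specialization map $\mathrm{H}^n(Z_\sigma,\Q)\to V_\sigma$ has image $\ker N$, by the local invariant cycle theorem \cite[6.2.9]{BBD82}. It is a morphism of mixed Hodge structures, as it factors through the cohomology of the special fibre of a semistable model \cite{Ste76}. Hodge classes lift along surjections of polarizable Hodge structures. Therefore $\mathrm{H}^n(Z_\sigma,\Q)_{(1)}$ surjects onto $(\ker N)_{(1)}$.

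The kernel of this surjection defines a subobject of the $1$-motive of Theorem~\ref{thm:deligne}. Its $\ell$-adic realization is the kernel of the $\ell$-adic specialization map on the realization of that $1$-motive. So the subobject is independent of $\sigma$ and is defined over $K$. Let $M$ be the quotient.
\end{proof}

\begin{prop}\label{prop:star}
Suppose that $f$ has good reduction over $\oh_K((t))$. If there is no non-zero abelian scheme over $\oh_K$, then \eqref{star} holds in every degree $w\geq1$. This is the case for $K=\Q$.
\end{prop}

\begin{proof}
Let $A$ be the abelian part of the $1$-motive of Lemma~\ref{lem:limitmotive} in degree $w$. Since $W_1\subseteq\ker N$, we have $2\dim A=\dim\Gr^W_1V_\sigma$. By Lemma~\ref{lem:abhyankar}, $V_\ell A$ is unramified outside $\ell$ for every $\ell$. So $A$ has good reduction everywhere by the criterion of N\'eron--Ogg--Shafarevich, and $A=0$. The last assertion is the theorem of Fontaine and Abrashkin \cite{Fon85,Abr87}.
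\end{proof}

\subsection{Integrality of the canonical constant}

Fix a relatively ample line bundle on $X$. The Lefschetz decomposition, with the usual signs, gives polarizations $Q$ of all $V_\sigma$ in degree $w$. They correspond to a single pairing $V_\ell\times V_\ell\to\Q_\ell(-w)$. In this subsection all limit Hodge structures are taken with respect to $t$.

\begin{prop}\label{prop:unit}
Suppose that $f$ has good reduction over $\oh_K((t))$ and satisfies \eqref{star} in degree $w$. Fix an embedding $\sigma_0$ and a rational vector $v\in V_{\sigma_0}$ with $N^wv\neq0$. Then there are an algebraic unit $a\in\overline{K}$ and rational vectors $v_\sigma\in V_\sigma$, with $N^wv_\sigma\neq0$ and $v_{\sigma_0}=v$, such that for every $\sigma$
$$c_t(v_\sigma)=\sigma(a)\quad\text{up to a root of unity}.$$
\end{prop}

\begin{proof}
The constant $c_t(v)$ is an extension class attached to the vector $N^{w-1}v$, which does not lie in $\ker N$. We first move it into $\ker N$ by taking the product with an elliptic curve.

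\emph{Step 1. The auxiliary curve.} Choose $u\in K(Y)$ with $u=t+O(t^2)$. Let $E$ be the elliptic curve
$$\mathsf{y}^2+\mathsf{x}\mathsf{y}=\mathsf{x}^3-u$$
over a suitable open subset of $Y$. It has $j=1/(u(1-432u))$ and split multiplicative reduction at $y_0$. So its Tate parameter is $q=t+O(t^2)$.

The element $q/t\in1+tK[[t]]$ has compatible roots of all orders. Hence the $\ell$-adic cohomology of $E$ over $K((t))$ is that of the Tate curve with parameter $t$. The latter is defined over $\Z((t))$, so this cohomology is good. By the K\"unneth formula, the cohomology of $X\times_YE$ is good as well, and it has unipotent monodromy.

Let $H_\sigma$ be the limit of $\mathrm{H}^1(E)$. As $dq/dt=1$ at $y_0$, it has a rational basis $e_1,\,e_0=Ne_1$ with $F^1_t=\C e_1$. Note that $V_\sigma\otimes H_\sigma$ is a direct summand of the limit cohomology of $X\times_YE$ in degree $w+1$.

\emph{Step 2. A subquotient of rank two.} Let $\sigma$ be arbitrary, and let $\Pi\subset W_0V_\sigma$ be a rational hyperplane. Write $\Pi=\{b\in W_0:Q(b,v')=0\}$ with $v'\in V_\sigma$ rational. Then $N^wv'\neq0$, and $v'$ is unique up to scalars and $W_{2w-2}$. Set
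$$\xi=N^{w-1}v'\otimes Ne_1-N^wv'\otimes e_1,$$
$$P'(\Pi)=\Pi\otimes e_0,\qquad P(\Pi)=W_0V_\sigma\otimes e_0+\Q\xi.$$
These spaces depend only on $\Pi$. They are killed by the monodromy logarithm $N\otimes1+1\otimes N$.

Let $\omega=v'+\eta\in F_t^w$ be as in Definition~\ref{def:c}. Then
$$\xi+N^{w-1}\eta\otimes e_0=N^{w-1}\omega\otimes e_0-N^wv'\otimes e_1$$
lies in $F^1_t\cap W_2$, and $N^{w-1}\eta$ lies in $W_0\otimes\C$. Hence $P'(\Pi)\subset P(\Pi)$ are mixed Hodge substructures, with types among $(0,0)$ and $(1,1)$.

The quotient $P(\Pi)/P'(\Pi)$ has the rational basis $\xi$ and $\nu\xi=N^wv'\otimes e_0$, where $\nu=N\otimes1$. For $b\in W_0\otimes\C$, the class of $b\otimes e_0$ in the quotient is $Q(b,v')S(v',v')^{-1}\nu\xi$. Therefore
\begin{equation}\label{eq:kummer}
F^1_t\big(P(\Pi)/P'(\Pi)\big)=\C\,\big(\xi+\tau_t(v')\,\nu\xi\big).
\end{equation}

The same formulas define $\ell$-adic subspaces $P'(\Pi_\ell)\subset P(\Pi_\ell)$ for any hyperplane $\Pi_\ell\subset W_0V_\ell$, once a basis of $\Q_\ell(1)$ is chosen. A change of this basis multiplies $N$, $Q$ and $\xi$ by scalars, so the subspaces do not depend on it.

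\emph{Step 3. The unit.} Let $M$ be the $1$-motive of Lemma~\ref{lem:limitmotive} for $X\times_YE$ in degree $w+1$. Let $\Pi_{\sigma_0}$ be the hyperplane defined by $v$. The structures $P'(\Pi_{\sigma_0})(1)\subset P(\Pi_{\sigma_0})(1)$ are the Hodge realizations of subobjects $M'\subset M''$ of $M_{\overline K}$. The quotient $M''/M'$ has the form $[\Lambda\to\mathbb{T}]$, with a lattice $\Lambda$ and a torus $\mathbb{T}$, both of rank one.

We regard $\nu$ as the logarithm of the action of $\Z(1)$ on the first tensor factor. It then induces an isomorphism
\begin{equation}\label{eq:nu}
\Lambda\otimes\Q\xrightarrow{\ \sim\ }X_*(\mathbb{T})\otimes\Q.
\end{equation}
Choose bases of the two sides that correspond under \eqref{eq:nu}. They identify $M''/M'$ with the $1$-motive $[\Z\to\mathbb{G}_m]$, $1\mapsto a$, for some $a\in\overline K^\times$ that is well defined up to roots of unity.

Let $L/K$ be a finite extension over which all of this is defined. The $\ell$-adic realization of $M''/M'$ is the extension of $\Q_\ell$ by $\Q_\ell(1)$ given by the Kummer class of $a$. It is a $G_L$-subquotient of $V_\ell M$, so it is unramified outside $\ell$ by Lemma~\ref{lem:abhyankar}. Hence $a$ has valuation zero at all finite places not above $\ell$. As $\ell$ is arbitrary, $a$ is a unit.

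\emph{Step 4. The conjugates.} Let $\sigma$ be arbitrary, and put $\Pi_\ell=\Pi_{\sigma_0}\otimes\Q_\ell$. The Hodge realization of $M'_\sigma$ is a rational subspace with $\Q_\ell$-span $P'(\Pi_\ell)(1)$. So it equals $P'(\Pi_\sigma)(1)$ for a rational hyperplane $\Pi_\sigma\subset W_0V_\sigma$ that spans $\Pi_\ell$. The Hodge realization of $M''_\sigma$ and the space $P(\Pi_\sigma)(1)$ are rational subspaces with the same $\Q_\ell$-span $P(\Pi_\ell)(1)$. They are therefore equal.

Let $v_\sigma$ be a vector defining $\Pi_\sigma$, with $v_{\sigma_0}=v$. The isomorphism \eqref{eq:nu} is the same whether it is computed at $\sigma$ or at $\sigma_0$. Indeed, after tensoring with $\Q_\ell$, both are given by the action of $I$ on $V_\ell$. Thus the extension described by \eqref{eq:kummer} for $v'=v_\sigma$ is the Hodge realization of $[\Z\to\mathbb{G}_m]$, $1\mapsto\sigma(a)$, compatibly with the chosen bases.

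It follows that $\tau_t(v_\sigma)\equiv\pm\log\sigma(a)/(2\pi i)$ modulo $\Q$. The sign depends only on conventions, and not on $\sigma$. Replacing $a$ by $a^{-1}$ if necessary, we obtain the proposition.
\end{proof}

\section{Bounds for the conformal radius}\label{sec:bounds}

\subsection{The bound and the case of equality}

For an embedding $\sigma$, pull $\mathrm{R}^wf_{\sigma*}\Q$ back to $\Hh$. When the monodromy at $y_0$ is unipotent, this gives a periodic variation with rational structure $V_\sigma$. It is $\Gamma_\sigma$-equivariant. Let $U_\sigma$ be the real vector space of morphisms of variations $\Sym^w\St\to V_\sigma\otimes\R$ on $\Hh$. The preimage $\widetilde\Gamma_\sigma$ of $\Gamma_\sigma$ in $\SL_2(\R)$ acts on $U_\sigma$. Since $U_\sigma$ consists of real tensors of type $(0,0)$, the polarizations give it an invariant definite form.

\begin{thm}\label{thm:main}
Suppose that $f$ has good reduction over $\oh_K((t))$, and that in degree $w$ it satisfies \eqref{star} and $N^w\neq0$. Then $\prod_{\sigma:K\to\C}R_\sigma\leq1$. If equality holds, then for every $\sigma$:
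\begin{enumerate}
\item There is a $\Gamma_\sigma$-stable decomposition of rational variations $V_\sigma=V_1\oplus V_2$ with $N^wV_2=0$ and $V_1\otimes\R=\Sym^w\St\otimes U_\sigma$.
\item The group $\Gamma_\sigma$ is conjugate in $\mathrm{PGL}_2(\R)$ to a group commensurable with $\mathrm{PSL}_2(\Z)$.
\item The group $\widetilde\Gamma_\sigma$ acts on $U_\sigma$ through a finite quotient, and $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ acts trivially.
\end{enumerate}
\end{thm}

\begin{proof}
Fix $\sigma_0$ and a rational $v\in V_{\sigma_0}$ with $N^wv\neq0$. Let $a$ and $v_\sigma$ be as in Proposition~\ref{prop:unit}. By \eqref{eq:crescale} and Theorem~\ref{thm:schwarz},
\begin{equation}\label{eq:local}
R_\sigma\,|\sigma(a)|=|c(v_\sigma)|\leq1
\end{equation}
for every $\sigma$. Multiply over the embeddings of $K(a)$. Since $a$ is a unit, we obtain $\prod_{\sigma:K\to\C}R_\sigma\leq1$.

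Now assume equality. Then each inequality \eqref{eq:local} is an equality, and in particular $|c(v)|=1$. We prove (1)--(3) for $\sigma_0$, which was arbitrary, and drop it from the notation. As $v$ was also arbitrary, the quadratic form \eqref{eq:quadratic} vanishes on a dense subset of $V_\R$. So $|c(v)|=1$ for all \emph{real} $v$ with $N^wv\neq0$.

The evaluation map $\Sym^w\St\otimes U\to V_\R$ is injective, because $\Sym^w\St$ is simple with scalar endomorphisms. Let $V_{1,\R}$ be its image, and let $V_{2,\R}$ be the orthogonal complement. Both are $\Gamma$-stable subvariations. The periodic variation $V_{2,\R}$ satisfies \eqref{star} and receives no non-zero morphism from $\Sym^w\St$. The canonical constant of a vector of $V_{2,\R}$ is the same whether it is computed in $V_{2,\R}$ or in $V_\R$. The strict inequality in Theorem~\ref{thm:schwarz} therefore forces $N^wV_{2,\R}=0$. In particular $U\neq0$.

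The matrix $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ acts on $U\subseteq\Hom(\Sym^w\St,V_\R)$ unipotently, and it preserves a definite form. So it acts trivially. Hence $N$ acts on $V_{1,\R}$ through the factor $\Sym^w\St$, and $N^wV_\R=\R e_0^w\otimes U$. As $\widetilde\Gamma$ is Zariski dense in $\SL_2$, the $\Gamma$-translates of this space span $V_{1,\R}$. Thus $V_{1,\R}$ is defined over $\Q$, and so is its complement. This proves (1).

Let $\mathfrak{g}\subseteq\End(V_1)$ be the $\Q$-span of the $\Gamma$-conjugates of $N|_{V_1}$. By Zariski density again, $\mathfrak{g}\otimes\R=\mathfrak{sl}_2(\R)$, acting through the first factor. So $\mathfrak g$ is a rational form of $\mathfrak{sl}_2(\R)$. It contains a non-zero nilpotent element, whence $\mathfrak{g}\simeq\mathfrak{sl}_2(\Q)$. Integral cohomology gives a $\Gamma$-stable lattice in $V_1$, and hence one in $\mathfrak{g}$. After conjugation, $\Gamma$ is therefore contained in a subgroup of $\mathrm{PGL}_2(\Q)$ commensurable with $\mathrm{PSL}_2(\Z)$. It has finite index there because it has finite covolume. This proves (2).

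Finally, the commutant of $\mathfrak{g}$ in $\End(V_1)$ is a rational form of $\End(U)$. The group $\Gamma$ acts on it preserving both a lattice and a definite form, hence through a finite group. So a subgroup of finite index in $\widetilde\Gamma$ acts on $U$ by real scalars of absolute value $1$. This proves (3).
\end{proof}

\subsection{Consequences}\label{subsec:consequences}

\begin{cor}\label{cor:threepoint}
Let $n$ be an integer with $0<|n|<16$, and let $X$ be smooth and projective over $\Z[t,1/t(1-nt)]$. Then for every $w\geq1$, all Jordan blocks of the monodromy on $\mathrm{H}^w$ at $t=0$ have size at most $w-1$.
\end{cor}

\begin{proof}
The element $1-nt$ is a unit in $\Z[[t]]$, so the family has good reduction over $\Z((t))$. Blocks of size $w$ are excluded by Proposition~\ref{prop:star}. The complex curve is uniformized by the Legendre modular function, $nt=16\zeta-128\zeta^2+\cdots$. Thus $R=16/|n|>1$, and Theorem~\ref{thm:main} excludes blocks of size $w+1$.
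\end{proof}

For $n=1$ the same holds at $1$ and $\infty$, since automorphisms of $\mathbb{P}^1_\Z$ permute the three cusps.

By a smooth projective family over $\M_{1,1}$ we mean a representable smooth proper morphism to $\M_{1,1}$ that carries a relatively ample line bundle.

\begin{cor}\label{cor:moduli}
Let $f:X\to\M_{1,1}$ be a smooth projective family, and let $w\geq1$. Then there is an isomorphism of rational variations of Hodge structure
$$\mathrm{R}^wf_*\Q\simeq\big(\Sym^w\mathrm{H}^1(\mathcal{E})\big)^{\oplus r}\oplus V_2,$$
where $r$ is the rank of $N^w$ and all Jordan blocks of $N$ on $V_2$ have size at most $w-1$. In particular $V_2=0$ if $w=1$, and $V_2$ is constant if $w=2$.
\end{cor}

\begin{proof}
Let $Y$ be the curve over $\Q$ that classifies elliptic curves with an embedding of $\mu_5$. Then $Y(\C)=\Gamma_1(5)\backslash\Hh$. The Tate curve defines a rational cusp of $Y$ with formal parameter $t=q=\zeta$, so $R=1$. The Tate curve is defined over $\Z((q))$, so the pull-back of $X$ to $Y$ has good reduction over $\Z((q))$.

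Condition \eqref{star} holds by Proposition~\ref{prop:star}. If $N^w=0$, take $V_2=\mathrm{R}^wf_*\Q$. Otherwise Theorem~\ref{thm:main} gives $V_1$ and $V_2$. The variation on $\Hh$ is equivariant for all of $\SL_2(\Z)$, so this group acts on $U$ and preserves $V_1$ and $V_2$. It is normally generated by $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$, and hence it acts trivially on $U$. Therefore
$$U=\Hom_{\SL_2(\Z)}\big(\Sym^w\mathrm{H}^1(\mathcal{E}),V_1\big)\otimes\R,$$
and a rational basis of $U$ gives the isomorphism. If $w=2$, the same normal generator acts trivially on $V_2$.
\end{proof}

\begin{cor}\label{cor:abelian}
Let $A$ be a polarized abelian scheme of relative dimension $g$ over $\M_{1,1}$. Then $A\simeq\mathcal{E}^g$ as abelian schemes.
\end{cor}

\begin{proof}
By Corollary~\ref{cor:moduli}, $\mathrm{H}_1(A,\Q)\simeq\mathrm{H}_1(\mathcal{E},\Q)^g$. The group ring of $\SL_2(\Z)$ surjects onto $\mathrm{M}_2(\Z)$. By Morita equivalence, $\mathrm{H}_1(A,\Z)=\mathrm{H}_1(\mathcal{E},\Z)\otimes\Lambda$, where $\Lambda\simeq\Z^g$ is the group of equivariant maps $\mathrm{H}_1(\mathcal{E},\Z)\to\mathrm{H}_1(A,\Z)$. These maps have type $(0,0)$. So $\Lambda$ is the group of homomorphisms $\mathcal{E}\to A$ over $\C$ \cite[4.4.3]{Del71}, or equivalently over $\overline{\Q}$. The map $\mathcal{E}\otimes\Lambda\to A$ is then an isomorphism over $\overline\Q$.

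The group $G_\Q$ acts on $\Lambda$ through a finite quotient. For each $\ell$, the group $\Lambda$ embeds equivariantly in the $I$-invariants of the good representation $\Hom(V_\ell\mathcal{E},V_\ell A)$ of $G_{\Q((q))}$. By Lemma~\ref{lem:abhyankar}, the action is unramified at every prime. By Minkowski's theorem it is trivial. So the isomorphism is defined over $\Q$. It and its inverse extend over $\Z$, because homomorphisms of abelian schemes over a dense open subset of a normal base extend uniquely \cite[I.2.7]{FC90}.
\end{proof}

\subsection{Comparisons and examples}

The table places Theorem~\ref{thm:intro} among the results recalled in the introduction.

\begin{center}
\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|l|l|l|}
\hline
 & Base & Degree & Conclusion\\
\hline
\cite{Fon93}, \cite{Abr90} & $\Spec\Z$ & $w\leq3$ & $h^{p,q}=0$ for $p\neq q$\\
\cite{Iha94}, \cite{Bos99}, \cite{BC22} & arithmetic surface, with positivity & $w=0$ & $\pi_1$ trivial or finite\\
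\cite{CDT25} & modular curve ($R=1$) & $w=0$ & integrality forces congruence\\
\hline
Theorem~\ref{thm:intro}(1) & curve over $\Q$ with $R>1$ & $w\geq1$ & $N^w=0$\\
Theorem~\ref{thm:intro}(2) & curve over $\Q$ with $R=1$ & $w\geq1$ & $N^w\neq0$ forces $\Sym^w\St$\\
\hline
\end{tabular}
\end{center}

\medskip
\noindent\textbf{Comparison with ramification bounds.} The bounds of \cite{CL11,Cou21} apply to a whole torsion representation, and they depend on its weights. Here only a subquotient of rank two and an abelian variety are used. This is why the degree disappears from the estimate. The only ramification bound on which the proof depends is Fontaine's bound for finite flat group schemes, through Proposition~\ref{prop:star}.

\medskip
\noindent\textbf{Comparison with \cite{VZ04}.} The Arakelov equality recognizes the uniformizing variation from the degree of a Hodge bundle on the whole curve. Theorem~\ref{thm:schwarz} recognizes it from one number at one cusp, and Proposition~\ref{prop:unit} controls that number arithmetically.

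\begin{ex}\
\begin{enumerate}
\item The curve $\mathsf{y}^2+\mathsf{x}\mathsf{y}+t\mathsf{y}=\mathsf{x}^3+t\mathsf{x}^2$ has discriminant $t^4(1-16t)$ and multiplicative reduction at $t=0$. Its $w$-fold fibre power is smooth and projective over $\Z[t,1/t(1-16t)]$, and it is maximally degenerate in degree $w$. So the constant $1$ in Theorem~\ref{thm:intro} and the constant $16$ in Corollary~\ref{cor:threepoint} are optimal in every degree.
\item The Legendre family has $R=16$ and good reduction away from $2$. So the conclusion of Theorem~\ref{thm:intro} can fail as soon as one prime is inverted.
\item Theorem~\ref{thm:schwarz} needs no arithmetic hypothesis. Consider any variation on $\mathbb{P}^1(\C)\setminus\{0,1,\infty\}$ that has unipotent monodromy at $t=0$, is maximally degenerate there and satisfies \eqref{star}. Then $|c_t|\leq1/16$. The symmetric powers of the Legendre family attain this bound. The mirror quintic has $|c_t|=5^{-5}$.
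\end{enumerate}
\end{ex}

\begin{rem}\label{rem:limits}
Maximality of the degeneration is used twice. First, it makes the bound of Proposition~\ref{prop:ahlfors} asymptotically sharp at the cusp, so that the next term of the expansion can be compared. Second, it places the canonical constant in $W_2$, where Theorem~\ref{thm:deligne} applies. For Jordan blocks of size at most $w-1$ neither argument is available as it stands, and we make no claim about them.
\end{rem}

\end{document}
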